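# Arbitrarily fast blow-up for the mass-critical Hartree equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is no upper bound on the blow-up rate for the mass-critical Hartree equation in $\mathbb R^4$. Schwartz solutions with four times the ground state mass can blow up faster than any prescribed function, in finite or infinite time. We also construct rotating clusters of any number $m\ge2$ of solitons whose gradient norm grows like $t^{1/2}$, and deduce finite-time blow-up at the rate $|t|^{-3/2}$.

## 1. Introduction

We study
$$i\partial_tu+\Delta u+\Phi(|u|^2)u=0,\qquad \Phi(f)=\Gamma*f,\quad \Gamma(x)=|x|^{-2},\quad x\in\mathbb R^4.\tag{H}$$
Write $\|\cdot\|$ for the $L^2$ norm and $\mathcal S$ for the Schwartz space. Let $Q$ be the positive radial solution of $-\Delta Q+Q=\Phi(Q^2)Q$, and let $M=\|Q\|^2$. The mass $\|u\|^2$ and the energy $E(u)=\frac12\|\nabla u\|^2-\frac14\int\Phi(|u|^2)|u|^2$ are conserved. If $u$ solves (H) for $t>0$, its pseudo-conformal transform
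$$w(t,x)=|t|^{-2}e^{-i|x|^2/(4|t|)}\,u(1/|t|,x/|t|)\tag{1.1}$$
solves (H) for $t<0$. The choice $u=e^{it}Q$ gives blow-up at the *pseudo-conformal rate* $\|\nabla w(t)\|\asymp|t|^{-1}$.

### Previous results

How fast can a solution blow up? For the radial mass-supercritical, energy-subcritical nonlinear Schrödinger equation (NLS), Merle, Raphaël and Szeftel [MRS] proved a universal upper bound. Martel and Raphaël [MR] point out that no such bound is available in the mass-critical case. The recent universal estimates of Kwak and Kwon [KK] bound the rate from below.

To our knowledge, the best constructions are as follows.

* For (H), every rigorously determined rate is pseudo-conformal. This includes the minimal-mass solutions [MXZ, MMZ], the solutions of Krieger, Lenzmann and Raphaël [KLR], and the multi-bubble solutions of Gómez, Schmid and Wu [GSW] and Schmid and Wu [SW].
* For the mass-critical local NLS on $\mathbb R^d$, the fastest known rates are $|\log|t||/|t|$ in finite time and $\log t$ in infinite time [MR].
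* For the critical generalized KdV equation, arbitrarily large power rates occur for slowly decaying data [MMR].

Known global Hartree multisolitons follow expanding orbits of the many-body problem. Bounded orbits have been followed only for finite times, in three dimensions [W].

### New results

**Theorem 1.** Let $F:[0,\infty)\to[1,\infty)$ be any nondecreasing function.

1. There is a solution $u\in C([0,\infty);\mathcal S)$ of (H) with mass $4M$, zero energy and constant $\|xu(t)\|$, such that
$$\|\nabla u(t)\|\ge F(t)\qquad\text{for all }t\ge0.$$
2. There is a solution $w\in C((-\infty,0);\mathcal S)$ of mass $4M$, with $|w(t)|^2\rightharpoonup4M\delta_0$ as $t\uparrow0$, such that
$$\|\nabla w(t)\|\ge F(1/|t|)\qquad\text{for all }t<0\text{ close to }0.$$

**Theorem 2.** For every $m\ge2$ there is a solution $u\in C([0,\infty);\mathcal S)$ of mass $mM$ and zero energy with
$$\|\nabla u(t)\|\asymp t^{1/2}\qquad(t\to\infty).$$
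It consists of $m$ solitons, in the sense of (6.1) below. Their centres form a regular polygon whose radius tends to $1$ and whose angle of rotation is $\Omega t+O(\log t)$, where $\Omega^2=M(m^2-1)/6$. Its transform (1.1) satisfies $\|\nabla w(t)\|\asymp|t|^{-3/2}$.

The proofs use the long-range interaction in (H). We make no claim about the local NLS.

### Method

We start from the idea of [SW], which develops [KMR, GSW]. One expands a soliton cluster to arbitrary order in translation-invariant variables, lets the centres follow the inverse-square many-body law, and applies (1.1). We use this on *bounded* orbits, with three further ingredients.

* **A tidal law.** A soliton of width $\ell$ at distance $r$ from its nearest neighbour obeys $\ddot\ell\asymp\ell^5r^{-8}$, up to modulation errors. It can therefore keep shrinking, so $\ell/r\to0$ although $r$ is bounded.
* **Stability in $L^2$.** The localized energies in the works above produce errors that are too large here. We replace them with a conserved quadratic form modelled on Bogoliubov's quasi-particle number.
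* **Near-collisions.** We find a bounded four-body orbit with arbitrarily deep near-collisions at bounded time intervals, and show that solitons can follow it. This uses a negatively curved Jacobi–Maupertuis metric, an idea of Montgomery [Mo]; see also [JM].

The compactness scheme goes back to Merle [Me]. Topological shooting was used for multisolitons in [CMM, MR].

## 2. Preliminaries

Put $(f,g)=\operatorname{Re}\int f\bar g$, $\langle y\rangle=(1+|y|^2)^{1/2}$, $\Lambda=2+y\cdot\nabla$ and $M_2=\|yQ\|^2$. We often use the Hardy–Littlewood–Sobolev and Sobolev inequalities
$$\|\Phi(f)\|_4+\|\nabla\Phi(f)\|\lesssim\|f\|_{4/3},\qquad\|f\|_4\lesssim\|\nabla f\|.\tag{2.1}$$

We use the standard Cauchy theory [Caz]. Equation (H) is locally well posed in $H^1$. Solutions continue while $\|\nabla u\|$ is bounded, and regularity in $\Sigma^j=H^j\cap L^2(\langle x\rangle^{2j}dx)$ persists. The quantities $I(u)=\|xu\|^2$ and $D(u)=4\operatorname{Im}\int\bar u\,x\cdot\nabla u$ satisfy
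$$\dot I=D,\qquad\dot D=16E.\tag{2.2}$$

Let
$$L_-=-\Delta+1-\Phi(Q^2),\qquad L_+f=L_-f-2\Phi(Qf)Q,\qquad Lf=L_+\operatorname{Re}f+iL_-\operatorname{Im}f.$$
We quote the following facts from [KLR] and [GSW, §2].

* $Q\in\mathcal S$, and $L_\pm$ have essential spectrum $[1,\infty)$. Moreover $L_-\ge0$, $\ker L_-=\mathbb RQ$ and $\ker L_+=\operatorname{span}\{\partial_jQ\}$.
* For a radial function $\rho$,
$$L_+\Lambda Q=-2Q,\quad L_+\rho=-|y|^2Q,\quad L_-(yQ)=-2\nabla Q,\quad L_-(|y|^2Q)=-4\Lambda Q.$$
* If $f$ is orthogonal to $Q$, $y_jQ$, $|y|^2Q$ and $i\rho$, then
$$(Lf,f)\gtrsim\|f\|_{H^1}^2.\tag{2.3}$$

By elliptic regularity and weighted estimates, $H^2$ solutions of $L_\pm f\in\mathcal S$ belong to $\mathcal S$. Integration by parts gives
$$(\Lambda Q,Q)=0,\quad(\Lambda Q,|y|^2Q)=-M_2,\quad(\rho,Q)=-\tfrac12M_2,\quad(\partial_iQ,y_jQ)=-\tfrac12M\delta_{ij}.\tag{2.4}$$

**Symmetry.** We use a group $G\subset SO(k)$ of order $m$, acting on the first $k$ coordinates.

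* For Theorem 1, $k=3$ and $G$ consists of the four diagonal matrices in $SO(3)$.
* For Theorem 2, $k=2$ and $G$ is cyclic.

Solutions are $G$-invariant. Solutions and profiles are even in each of the last $4-k$ coordinates, and all vector parameters lie in $\mathbb R^k$. Set
$$r(z)=\min_{g\ne1}|z-gz|,\qquad U(z)=M\sum_{g\ne1}|z-gz|^{-2}\asymp r(z)^{-2}.$$
Pairing $g$ with $g^{-1}$ gives $\nabla U(z)=2M\sum_{g\ne1}(\nabla\Gamma)(z-gz)$. Implicit constants may depend on $G$.

## 3. The tidally deformed soliton

### 3.1 The moving frame

For $P=(\gamma,z,v,\ell,p)$ with $\ell>0$, define the unitary map
$$\mathcal Tf(x)=\ell^{-2}\exp\!\big(i\gamma+\tfrac i2\ell v\cdot y+\tfrac i4\ell p|y|^2\big)f(y),\qquad y=\frac{x-z}\ell.$$
With $r=r(z)$, put
$$\eta=\frac\ell r,\qquad Z=\frac{\ell^3}{r^4},\qquad b=\ell p,\qquad\xi=\ell v,\qquad d_g=\frac{z-gz}\ell,\qquad\zeta_g=\frac{d_g}{|d_g|^2}.$$
The small variables are $X=((\zeta_g)_{g\ne1},\xi,b)$. Note that $\max_g|\zeta_g|=\eta$.

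Let $P$ depend on $t$, and write $\partial_s=\ell^2\partial_t$. For any real polynomial $\psi=\alpha+\beta\cdot y+\kappa|y|^2$, direct calculation gives
$$\ell^2\mathcal T^{-1}(i\partial_t+\Delta)\mathcal T=i\partial_s+\Delta-1-\psi-\mathcal M.\tag{3.1}$$
Here $\mathcal M=i\mu_1\Lambda+i\mu_2\cdot\nabla+\mu_3+\mu_4\cdot y+\mu_5|y|^2$, with
$$\mu_1=\ell(\dot\ell-p),\qquad\mu_2=\ell(\dot z-v),\qquad\mu_3=\ell^2\big(\dot\gamma-\tfrac12v\cdot\dot z+\tfrac14|v|^2\big)-1-\alpha,$$
$$\mu_4=\tfrac12\ell^3\dot v-\tfrac12b\mu_2-\beta,\qquad\mu_5=\tfrac14\ell^3\dot p-\tfrac14b\mu_1-\kappa.$$
For bounded $X$ we have $\partial_sX=\mathcal DX+O(|\mu|)$, where $\xi_g=\xi-g\xi$ and
$$\mathcal D=\sum_{g\ne1}\big(b\zeta_g+|\zeta_g|^2\xi_g-2(\zeta_g\cdot\xi_g)\zeta_g\big)\cdot\partial_{\zeta_g}+(b\xi+2\beta)\cdot\partial_\xi+(b^2+4\kappa)\partial_b.$$

### 3.2 The formal profile

We work with formal power series in $X$. The symbol $O_n$ denotes terms of degree at least $n$. For $\zeta=d/|d|^2$, expand
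$$\Gamma(d+y)=\frac{|\zeta|^2}{1+2\zeta\cdot y+|\zeta|^2|y|^2}=\sum_{n\ge0}H_n(\zeta,y).$$
The polynomial $H_n$ is homogeneous of degree $n+2$ in $\zeta$. In $y$ it is harmonic and homogeneous of degree $n$. Define
$$W[V](y)=\sum_{g\ne1}\sum_n\int H_n(\zeta_g,y-gy')|V(y')|^2dy',\qquad W_n(y)=M\sum_{g\ne1}H_n(\zeta_g,y).$$
Thus $W[V]$ is the potential created by the other solitons. By the mean value property, $W[Q]=\sum_nW_n$.

**Lemma 3.** There are formal series $V=Q+O_4$, with coefficients in $\mathcal S$, and $\psi=W_0+W_1+O_8$, such that
$$i\mathcal DV+\Delta V-V+\Phi(|V|^2)V+(W[V]-\psi)V=0,\tag{3.2}$$
$$\int(1,y,|y|^2)|V|^2=(M,0,M_2).\tag{3.3}$$
They satisfy $E(V)=O_8$ and $\operatorname{Im}\int\bar V\nabla V=0=\operatorname{Im}\int\bar V\,y\cdot\nabla V$. For a constant $c_*>0$,
$$\beta=\nabla W_1+O_9,\qquad\kappa=c_*|\nabla^2W_2|^2+O_9.\tag{3.4}$$

*Proof. Construction.* Start with $V_0=Q$ and $V_1=\psi_0=\psi_1=0$. Since $\beta,\kappa=O_2$, the operator $\mathcal D$ raises degrees.

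Suppose that the truncation $V^{<n},\psi^{<n}$ solves (3.2)–(3.3) modulo $O_n$. Let $F_n$ be the degree $n$ part of the residual in (3.2). We must solve
$$LV_n+\psi_nQ=F_n.$$
Pairing the residual with $iV^{<n}$ gives $\frac12\mathcal D\|V^{<n}\|^2=O_{n+1}$. Hence $\operatorname{Im}F_n\perp Q$, and the imaginary part is solvable.

For the real part, choose $\beta_n$ so that $\operatorname{Re}F_n-\beta_n\cdot yQ\perp\nabla Q$. Let $f_n$ be a preimage of this function under $L_+$. For any $\alpha_n,\kappa_n,a_n$, a solution is
$$\operatorname{Re}V_n=f_n+\tfrac12\alpha_n\Lambda Q+\kappa_n\rho+a_n\cdot\nabla Q.$$
At degree $n$, (3.3) prescribes the products of $V_n$ with $Q$, $|y|^2Q$ and $yQ$. By (2.4), these conditions determine $\kappa_n$, $\alpha_n$ and $a_n$ in turn.

*Low degrees.* For $n=2,3$ take $V_n=0$ and $\psi_n=W_{n-2}$; a similar cancellation appears in [W]. Then $f=V-Q=O_4$. The zeroth and first moments of $|V|^2-Q^2$ vanish, so
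$$W[V]=\sum_nW_n+(\text{a term }O_8\text{ independent of }y)+O_9.\tag{3.5}$$
Modulo $O_8$, the problem is therefore linear:
$$i\mathcal Df-Lf+\Big(\sum_nW_n-\psi\Big)Q=0,\qquad f\perp Q,\ yQ,\ |y|^2Q.$$
Let $\mathcal S_{\ge2}$ consist of the Schwartz functions with no spherical harmonics of degree $0$ or $1$. It contains $W_nQ$ for $n\ge2$, and $L$ is invertible on it. For $4\le n\le7$ we can thus take $\psi_n=0$ and $V_n$ with coefficients in $\mathcal S_{\ge2}$. In particular $V_4=L_+^{-1}(W_2Q)$, and
$$(i\mathcal DV,\nabla V)=O_9,\qquad(i\mathcal DV,\Lambda V)=O_9.$$

*Identities.* Pair (3.2) with $iy_jV$ and with $i|y|^2V$. By (3.3), this gives the two vanishing imaginary parts.

Pairing with $\nabla V$ gives $M\beta=\int\nabla W[V]\,|V|^2+O_9$. Insert (3.5). The contribution of $W_2$ vanishes by (3.3). For $n\ge3$ we have $\int\nabla W_n\,Q^2=0$, so the contribution is $O_9$. This proves the formula for $\beta$.

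Pairing with $\Lambda V$ gives
$$\kappa M_2=2E(V)+\tfrac12\int y\cdot\nabla W[V]\,|V|^2+O_9.$$
Put $\mathcal A=(L_+V_4,V_4)=(W_2Q,V_4)$. The functional $E+\frac12\|\cdot\|^2$ has a critical point at $Q$, with Hessian $L$. Since $E(Q)=0$ and $\|V\|=\|Q\|$, we get $2E(V)=\mathcal A+O_9$. By (3.3), (3.5) and $\int W_nQ^2=0$ for $n\ge1$, the integral equals $4\mathcal A+O_9$. Hence
$$\kappa M_2=3\mathcal A+O_9.$$
Finally, $\mathcal A$ is an $O(4)$-invariant quadratic form in the traceless symmetric matrix $\nabla^2W_2$. It is positive definite by (2.3), so it is a positive multiple of $|\nabla^2W_2|^2$. ∎

### 3.3 The approximate solution

By Borel's lemma, choose smooth functions $V(X)\in\mathcal S$ and $\psi(X)$ with these Taylor series. Assume for now that
$$\tfrac12\le|z|\le2,\qquad|v|^2\le4U(z),\qquad0<p\le1,\qquad\eta\ll1.\tag{3.6}$$
Then $|X|\lesssim\eta$. Each $d_g$ has vanishing fourth component, so $\partial_4^2W_2=-2M\sum_g|\zeta_g|^4$. Thus (3.4) gives
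$$\beta=\tfrac12\ell^3\nabla U(z)+O(\eta^9),\qquad\kappa\asymp\eta^8.\tag{3.7}$$

Write $\operatorname{Sym}f=\sum_{g\in G}f\circ g^{-1}$, and define
$$R=R_P=\operatorname{Sym}\mathcal TV(X).$$
The notation $O(\eta^\infty)$ means $O(\eta^n)$ for every $n$. Products of distinct bubbles have this size in the moving frame.

The true potential of the other bubbles is $\sum_{g\ne1}\int\Gamma(d_g+y-gy')|V(y')|^2dy'$. It differs from the terms of $W[V]$ of degree less than $n$ by $O(\eta^n\langle y\rangle^n)$, and the same holds for each $y$-derivative. For $|y|,|y'|\le1/(4\eta)$ this is Taylor's formula. For larger $y'$, use the decay of $V$. For larger $y$, estimate each term separately.

Consequently, (3.1) and (3.2) give
$$\mathcal E:=i\partial_tR+\Delta R+\Phi(|R|^2)R=\ell^{-2}\operatorname{Sym}\mathcal T\Psi,\qquad\Psi=-\mathcal MQ+O(\eta|\mu|+\eta^\infty)\ \text{ in }\mathcal S.\tag{3.8}$$
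The identities of Lemma 3, together with $\int W[V]|V|^2=M\ell^2U+O(\eta^8)$, give
$$\begin{aligned}
\|R\|^2&=mM+O(\eta^\infty),\\
I(R)&=m(M|z|^2+M_2\ell^2)+O(\eta^\infty),\\
D(R)&=2m(Mz\cdot v+M_2b)+O(\ell^{-1}\eta^\infty),\\
E(R)&=\tfrac{mM}4\big(\tfrac12|v|^2-U(z)\big)+\tfrac{mM_2}8p^2+O(Z^2).
\end{aligned}\tag{3.9}$$

## 4. A conserved quadratic form on $L^2$

Operators in this section are real-linear, and adjoints refer to $(\cdot,\cdot)$. Let
$$\mathcal N=\operatorname{span}_{\mathbb R}\{iQ,\ iy_jQ,\ i|y|^2Q,\ \Lambda Q,\ \partial_jQ,\ \rho\},\qquad\mathcal Y=(i\mathcal N)^\perp.$$
Then $L\mathcal N\subset i\mathcal N$, and (2.4) shows that $L^2=\mathcal Y\oplus\mathcal N$. Let $\Pi$ be the projection onto $\mathcal Y$ along $\mathcal N$. The two summands are orthogonal for the form $(L\cdot,\cdot)$, so
$$\tilde L:=\Pi^*L\Pi+(1-\Pi)^*(1-\Pi)=L+(1-\Pi)^*(1-L)(1-\Pi).\tag{4.1}$$
The difference $\tilde L-L$ has finite rank and a Schwartz kernel. By (2.3), $(\tilde Lf,f)\gtrsim\|f\|_{H^1}^2$ for all $f\in H^1$.

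**Lemma 4.** There is a symmetric operator $K$ such that:

1. $\langle y\rangle^nK\langle y\rangle^n:L^2\to H^1$ is bounded for every $n$;
2. $\|f\|^2+(Kf,f)\gtrsim\|f\|^2$;
3. $(\tilde Lf,\,i(1+K)f)=0$ for all $f\in H^1$.

*Proof.* For $\lambda\in\mathbb R$, the inverse $S_\lambda=(\tilde L+i\lambda)^{-1}$ exists by the Lax–Milgram theorem. It is uniformly bounded on $L^2$, and $S_\lambda^*=S_{-\lambda}$.

The operator $L_0f=L_-f+Q\int Qf$ is complex-linear, self-adjoint and coercive. Put $S^0_\lambda=(L_0+i\lambda)^{-1}$ and $Y=\tilde L-L_0$. By (2.1), $\langle y\rangle^nY\langle y\rangle^n$ is bounded on $L^2$ for every $n$. Moreover,
$$\|\langle y\rangle^nS^0_\lambda\langle y\rangle^{-n}\|_{L^2\to H^j}\lesssim_n\langle\lambda\rangle^{j/2-1},\qquad j=0,1.\tag{4.2}$$
For $n=0$ this follows from the spectral theorem. The general case follows by induction, since $[y_i,S_\lambda^0]=-S_\lambda^0[y_i,L_0]S_\lambda^0$ and $[y_i,L_0]-2\partial_i$ has a Schwartz kernel.

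We have
$$S_\lambda=S^0_\lambda-S^0_\lambda(Y-YS_\lambda Y)S^0_\lambda.$$
By (4.2) and its adjoint, the last term is $O(\langle\lambda\rangle^{-3/2})$ in each norm appearing in (1). Also, $\pi^{-1}\int_{-a}^aS^0_\lambda\,d\lambda\to1$ strongly as $a\to\infty$. We may therefore define
$$(1+K)f=-\frac i\pi\lim_{a\to\infty}\int_{-a}^aS_\lambda(if)\,d\lambda.$$
This $K$ is symmetric and satisfies (1). In particular, it is compact.

Let $f_\lambda=S_\lambda(if)$. For $f\ne0$,
$$((1+K)f,f)=\frac1\pi\int(f_\lambda,if)\,d\lambda=\frac1\pi\int(\tilde Lf_\lambda,f_\lambda)\,d\lambda>0.$$
Compactness of $K$ now gives (2). For $f\in H^2$,
$$(\tilde Lf,f_\lambda)=(f,if-i\lambda f_\lambda)=\lambda(if,S_\lambda if).$$
This is odd in $\lambda$, so its symmetric integral vanishes. That proves (3) on $H^2$, and density gives it on $H^1$. ∎

## 5. Effective dynamics

We first construct solutions whose solitons expand, and later reverse time. Call $P_0$ *admissible* if
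$$\gamma_0=0,\quad|z_0|=1,\quad r(z_0)\ge1/m,\quad z_0\cdot v_0=0,\quad|v_0|^2=2U(z_0),\quad p_0=\ell_0^3.$$
Let $u$ solve (H) with $u(0)=R_{P_0}$. For small $\ell_0$, (3.9) gives
$$E(u)=O(\ell_0^6),\qquad D(u(0))=O(\ell_0^4),\qquad I(u(0))=mM+O(\ell_0^2).\tag{5.1}$$

Write $u=R_P+\varepsilon$ and $e=\mathcal T^{-1}\varepsilon$. We determine $P(t)$ by $P(0)=P_0$ and
$$e\perp y_jQ,\ \ |y|^2Q,\ \ i\Lambda Q,\ \ i\partial_jQ,\ \ i\rho.\tag{5.2}$$
For $j>k$ these conditions hold by parity. Put $\mathcal R=\mathcal T^{-1}R$, $\tilde\Psi=\ell^2\mathcal T^{-1}\mathcal E$ and $\phi=\Phi(2\operatorname{Re}\bar{\mathcal R}e+|e|^2)$. Then
$$i\partial_se=\big(-\Delta+1-\Phi(|\mathcal R|^2)+\psi+\mathcal M\big)e-\phi\,(\mathcal R+e)-\tilde\Psi.\tag{5.3}$$

Differentiating (5.2) gives a linear system for $\mu$. Up to $O(\eta+\|e\|)$, its matrix is that of $\mu\mapsto(\mathcal MQ,i\varphi)$, with $\varphi$ running through (5.2). This matrix is invertible by (2.4). Since $\dot P\mapsto\mu$ is an affine bijection, $P$ solves an ordinary differential equation. Its right side is locally Lipschitz in $P$ and in $u(t)\in H^1$. Thus $P(t)$ is well defined and depends continuously on $P_0$.

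**Proposition 5.** There is $N_0$ such that for each $N\ge N_0$ there is $\delta_N>0$ with the following property. For admissible data, $u$ and $P$ can be continued as long as
$$\ell+p\le\delta_N,\qquad Z\le1.\tag{5.4}$$
On any interval $[0,T]$ on which (5.4) holds,
$$\|\varepsilon\|\le b^N,\qquad\|\nabla u\|\lesssim\ell^{-1},\qquad\|xu\|\lesssim1,\tag{5.5}$$
$$|\dot\ell-p|+|\dot z-v|\lesssim b^N,\qquad\dot p\asymp\ell^5r^{-8},\qquad p\gtrsim\ell^3.\tag{5.6}$$
Moreover, the $C^2$ curve $q(t)=z_0+\int_0^tv$ satisfies $|q-z|\lesssim b^{N-1}$ and
$$\begin{gathered}\ddot q=\nabla U(q)+O(Z^2/r),\qquad\tfrac12|\dot q|^2-U(q)=O(p^2+Z^2),\\ |q|^2=1+O(\ell^2),\qquad q\cdot\dot q=O(b).\end{gathered}\tag{5.7}$$

*Proof.* Take $N\ge10$. Implicit constants will be independent of $N$ once $\delta_N$ is small. We assume, and then strictly improve, the bounds
$$\|e\|\le b^N,\quad\ell\ge\ell_0/2,\quad p\ge\ell^4,\quad\tfrac12\le|z|\le2,\quad|v|^2\le4U(z).\tag{5.8}$$
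Together with (5.4), they imply $\eta\le\ell^{1/4}$, $\eta(0)\lesssim\ell$ and $\ell^5\le b\lesssim\eta$. Thus the terms $O(\ell^{-2}\eta^\infty)$ and $O(\eta(0)^\infty)$ are at most $b^{2N}$. Set $\omega=\eta^4b^N$, and note that $b^{3N/2}\lesssim\omega$.

*Step 1: energy and mass.* By (2.1) and (5.1),
$$\|\nabla u\|^2\lesssim1+\|u\|_{8/3}^4\lesssim\ell^{-2}+\|\varepsilon\|^2\|\varepsilon\|_4^2,\qquad\|\varepsilon\|_4\lesssim\|\nabla u\|+\ell^{-1}.$$
Hence $\|\nabla u\|\lesssim\ell^{-1}$. It follows that
$$\|e\|_4\lesssim1,\qquad\|e\|_{8/3}\lesssim\|e\|^{1/2},\qquad\|\phi\|_4\lesssim\|e\|.\tag{5.9}$$
By symmetry, $\|u\|^2=\|R\|^2+2m(V,e)+\|e\|^2$. Conservation of mass and (3.9) give $|(V,e)|\lesssim b^{2N}$. With (5.2) and (4.1), this yields
$$|(e,Q)|+\|(1-\Pi)e\|+\|(\tilde L-L)e\|\lesssim\omega.\tag{5.10}$$

*Step 2: the nonlocal term.* Let $\phi_0=2\Phi(Q\operatorname{Re}e)$. We claim that
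$$|(\phi V-\phi_0Q,\varphi)|\lesssim\omega\|\varphi\|+\|e\|^2\|\varphi\|_{8/3}.\tag{5.11}$$
The part $\Phi(|e|^2)$ of $\phi$ gives the last term, because $\Gamma\in L^{8/5}_{\rm loc}$ implies $\|\Phi(|V\varphi|)\|_\infty\lesssim\|\varphi\|_{8/3}$. The bubble $g=1$ gives $\phi_0Q+O(\omega)$ in $L^2$, since $V-Q=O(\eta^4)$.

By $G$-invariance of $\varepsilon$, each other bubble contributes
$$2\iint\Gamma(d_g+y-gy')f_1(y)f_2(y')\,dy\,dy',\qquad f_1=\operatorname{Re}V\bar\varphi,\quad f_2=\operatorname{Re}\bar Ve.$$
Here $\|\langle y\rangle^6f_1\|_{4/3}\lesssim\|\varphi\|$ and $\|\langle y\rangle^6f_2\|_{4/3}\lesssim\|e\|$. Replace $\Gamma$ by its first-order Taylor polynomial at $d_g$. The error is $O(\eta^4\|e\|\|\varphi\|)$: use Taylor's formula for $|y|,|y'|\le1/(4\eta)$, and the weights and (2.1) elsewhere. The polynomial involves $f_2$ only through its zeroth and first moments. These are $O(\omega)$ by Step 1 and (5.2). This proves (5.11).

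*Step 3: modulation.* By Section 3.3,
$$|\Phi(|\mathcal R|^2)-\Phi(Q^2)-\psi|\lesssim\eta^4\langle y\rangle^4,\qquad\|\langle y\rangle^{-4}(\mathcal R-V)\|_4\lesssim\eta^4,$$
$$\|\langle y\rangle^{-4}(\tilde\Psi+\mathcal MQ)\|\lesssim\eta|\mu|+b^{2N}.$$
Inserting these bounds, (5.9) and (5.11) into (5.3) gives
$$|(i\partial_se-Le-\mathcal MQ,\varphi)|\lesssim(\omega+\eta|\mu|)\,\|\langle y\rangle^4\varphi\|_{H^1}.\tag{5.12}$$
Take $\varphi$ to be $i$ times a function in (5.2). Then $(i\partial_se,\varphi)=0$. Also $(Le,\varphi)=O(\omega)$ by (5.10), because $L\varphi\in i\mathcal N$. Hence
$$|\mu|\lesssim\omega.\tag{5.13}$$

Since $\eta^4\le\ell$ and $\omega\lesssim\eta^9$, (3.7) now gives the first two statements of (5.6), and $\dot v=\nabla U(z)+O(Z^2/r)$. In particular, $\ell$, $p$ and $b$ increase, and
$$\partial_sb\gtrsim b^2+\eta^8\ge2b\eta^4,\qquad\int_0^tb^j\,dt'\lesssim b(t)^{j-1}\quad(j\ge1).\tag{5.14}$$
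The second estimate uses $b\lesssim\ell\dot\ell$. As $r\le4$, the function $p^2-c\ell^6$ increases for small $c$. Thus $p\gtrsim\ell^3$, which also gives $t\lesssim\ell_0^{-2}$.

*Step 4: the remainder.* Define
$$\mathcal F=\frac1m\|e\|^2+(Ke,e).$$
Let $e_1$ be the restriction of $e$ to $|y|<1/(2\eta)$. Let $\varepsilon_{\rm out}$ be the restriction of $\varepsilon$ to the complement of the $m$ disjoint balls $|x-gz|<r/2$. Symmetry and Lemma 4 give
$$\mathcal F=\|e_1\|^2+(Ke_1,e_1)+\tfrac1m\|\varepsilon_{\rm out}\|^2+O(\eta\|e\|^2)\gtrsim\|e\|^2.$$

By (5.3), symmetry, (5.9)–(5.11) and (5.13),
$$\frac1{2m}\partial_s\|e\|^2=-(\phi V,ie)+O(\omega b^N)=(\tilde Le,ie)+O(\omega b^N).$$
Here we used $(Le,ie)=-(\phi_0Q,ie)$. Taking $\varphi=iKe$ in (5.12) gives
$$\tfrac12\partial_s(Ke,e)=(\tilde Le,iKe)+O(\omega b^N).$$
The main terms cancel by Lemma 4(3). Therefore, by (5.14),
$$|\partial_s\mathcal F|\lesssim\eta^4b^{2N}\lesssim b^{2N-1}\partial_sb.$$
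Since $e(0)=0$, we obtain $\|e\|^2\le Cb^{2N}/N$. Choosing $N_0\ge4C$ improves the first bound in (5.8).

*Step 5: the centres.* By (3.8) and (5.13), $\|\mathcal E\|\lesssim\ell^{-2}b^N$. Also,
$$\||x|^2R\|+\|(2+x\cdot\nabla)R\|+\|E'(R)\|\lesssim\ell^{-2}.$$
Thus $R$ satisfies $\dot E=0$ and (2.2) up to errors $O(b^{N-4})$. Integrate, using (5.1), (5.14) and $t\lesssim\ell_0^{-2}$:
$$E(R)=O(\ell_0^6+b^{N-5}),\quad D(R)=O(\ell_0^4+b^{N-6}),\quad I(R)-mM=O(\ell_0^2+b^{N-7}).$$
These quantities are $O(p^2)$, $O(b)$ and $O(\ell^2)$, respectively. By (3.9), the last three statements of (5.7) hold with $(z,v)$ in place of $(q,\dot q)$.

All bounds in (5.8) are now strictly improved. They keep $u$ bounded in $H^1$ and $P$, modulo its phase, in a compact set. This justifies the continuation.

Finally, (5.6) and (5.14) give $|q-z|\lesssim b^{N-1}$, which transfers the estimates to $q$. The bound on $\|xu\|$ follows from (2.2), (5.1) and $t\lesssim\ell_0^{-2}$. ∎

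**Lemma 6.** For each integer $j\ge3$ there is $\delta'_j>0$ such that $\|\varepsilon\|_{\Sigma^j}\le1$ as long as $\ell+p\le\delta'_j$ and $Z\le1$.

*Proof.* We assume this bound and improve it. Constants may depend on $j$. We have
$$i\partial_t\varepsilon+\Delta\varepsilon+\Phi(|u|^2)\varepsilon=-\Phi\big(\operatorname{Re}\overline{(2R+\varepsilon)}\,\varepsilon\big)R-\mathcal E.$$
By (2.1), the right side is bounded in $H^j$ by a constant times $\ell^{-C}(\|\varepsilon\|_{H^{j-1}}+b^N)$.

For the commutator of derivatives with the real potential $\Phi(|u|^2)$, use
$$\|\Phi(f_1f_2)f_3\|\lesssim\|f_1\|\,\|f_2\|_8\|f_3\|_{8/3}\lesssim\|f_1\|\,\|f_2\|_{H^{3/2}}\|f_3\|_{H^{1/2}},$$
with $f_2$ the less differentiated factor of $|u|^2$. The commutator is then $O(\|u\|_{H^j}^2\|\varepsilon\|_{H^{j-1/2}})$. Interpolation with (5.5) gives
$$\tfrac d{dt}\|\varepsilon\|_{H^j}\lesssim\ell^{-C}b^{N/(2j)}.$$
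Since $b\le\ell$, we can choose $N=N(j)$ so large that (5.14) yields $\|\varepsilon\|_{H^j}\lesssim b^{2j}$.

Next use the interpolation inequality $\|\langle x\rangle^{j-1}f\|_{H^1}\lesssim\|\langle x\rangle^jf\|^{1-1/j}\|f\|_{H^j}^{1/j}$ [NP]. It gives
$$\tfrac d{dt}\|\langle x\rangle^j\varepsilon\|\lesssim\|\langle x\rangle^{j-1}\nabla\varepsilon\|+\ell^{-C}b^N\lesssim b^2.$$
Hence $\|\varepsilon\|_{\Sigma^j}\lesssim b$, which improves the bound when $\delta'_j$ is small. ∎

## 6. Passage to the limit and proof of Theorem 2

Fix $N=N_0$ and a small $\delta<\delta_{N_0}$.

**Lemma 7.** Consider a sequence of solutions with admissible data that satisfy (5.4) on $[0,T_n]$, where $T_n\to\infty$. Let $\ell_n(t),p_n(t),z_n(t)$ be their parameters at time $T_n-t$. Suppose that $\ell_n(0)+p_n(0)=\delta$. Suppose also that $r(z_n(t))$ has a positive lower bound on each bounded interval, uniformly in $n$.

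Then a subsequence of $(\ell_n,z_n)$ converges locally uniformly to some $(\ell,z)$ with $0<\ell(t)\lesssim t^{-1/2}$. There is a solution $u\in C([0,\infty);\mathcal S)$ with mass $mM$, zero energy and constant $\|xu\|$, such that
$$\Big\||u(t)|-\sum_{g\in G}\frac1{\ell(t)^2}Q\Big(\frac{\cdot-gz(t)}{\ell(t)}\Big)\Big\|\lesssim\ell(t),\qquad\|\nabla u(t)\|\asymp\frac1{\ell(t)}.\tag{6.1}$$
The constants in (6.1) depend only on $G$.

*Proof.* The functions $\ell_n$ and $p_n$ decrease, and $-\dot\ell_n\asymp p_n\gtrsim\ell_n^3$. Hence
$$\ell_n(t)\lesssim t^{-1/2},\qquad p_n(t)\lesssim t^{-1}.\tag{6.2}$$
On $[0,T+1]$, (5.6) gives $|\frac d{dt}(\ell_n+p_n)|\le C_T(\ell_n+p_n)$. Therefore
$$\ell_n(T)\gtrsim\ell_n(T+1)+p_n(T+1)\ge c_T>0.$$
The Arzelà–Ascoli theorem gives the limit $(\ell,z)$.

Let $u_n(t)$ be the complex conjugate of the $n$th solution at time $T_n-t$. Then $u_n$ solves (H), and by (5.5) it is bounded in $\Sigma^1$ on bounded intervals. Along a subsequence, $u_n(0)$ converges in $L^2$ to some $u_0\in\Sigma^1$. Let $u$ be the solution with this datum. By (2.1) and Hardy's inequality,
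$$\|\Phi(|f|^2)f-\Phi(|g|^2)g\|\lesssim(\|\nabla f\|+\|\nabla g\|)^2\|f-g\|.$$
Gronwall's lemma gives $u_n(t)\to u(t)$ in $L^2$ throughout the forward lifespan of $u$. Thus $\|\nabla u(t)\|\lesssim1/\ell(t)$, so $u$ is global for $t\ge0$.

The first estimate in (6.1) follows from (5.5) and $\|V-Q\|\lesssim\eta^4\le\ell$. It determines the mass. It also gives the lower bound on the gradient, since
$$1\lesssim\|u\|_{L^2(|x-z|<\ell)}\lesssim\ell\|u\|_4\lesssim\ell\|\nabla u\|.$$
By (2.2), $I(u(t))$ is a polynomial in $t$. It is bounded, so it is constant and $E(u)=0$.

Finally, fix $j\ge3$. By (6.2) and Lemma 6, there is a time $t_j$ at which $u_n(t_j)$ is bounded in $\Sigma^j$. Hence $u(t_j)\in\Sigma^j$, and persistence of regularity gives $u\in C([0,\infty);\Sigma^j)$. ∎

For these solutions, the transform (1.1) satisfies
$$\|\nabla w(t)\|=|t|^{-1}\|\nabla u(1/|t|)\|+O(1),\qquad\|xw(t)\|=O(|t|).\tag{6.3}$$

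**Proof of Theorem 2.** Take $z_0=(1,0)$ and $v_0=(0,-\Omega)$. These data are admissible because
$$2U(z_0)=\frac M2\sum_{j=1}^{m-1}\sin^{-2}(\pi j/m)=\Omega^2.$$
Here $r=2|z|\sin(\pi/m)\asymp1$, so $Z\lesssim\delta^3<1$ while $\ell+p\le\delta$. By (5.6) and $p_0=\ell_0^3$, we have $\dot\ell\asymp p\asymp\ell^3$. Thus $\ell+p$ reaches $\delta$ at a finite time, which tends to infinity as $\ell_0\to0$.

Lemma 7 applies, and $\ell(t)^{-2}-\ell(0)^{-2}\asymp t$. By (5.6) and (5.7), $|z_n|=1+O(\ell_n^2)$ and $\frac d{dt}\arg z_n=\Omega+O(\ell_n^2)$. Integrating and passing to the limit gives the motion of the centres. The rates follow from (6.1) and (6.3). ∎

## 7. A four-body orbit with deep near-collisions

From now on $k=3$ and $m=4$. Put $r_i^2=|z|^2-z_i^2$. Then
$$r=2\min_ir_i,\qquad U=\frac M4\sum_{i=1}^3r_i^{-2}.$$
Let $\mathbb S$ be the unit sphere in $\mathbb R^3$ with the six points $\pm\mathbf e_i$ removed. Give it the Jacobi–Maupertuis metric $\mathsf g=2U\mathsf g_0$, where $\mathsf g_0$ is the round metric. Since $U\asymp r^{-2}$, this metric is complete, and $\log r$ is Lipschitz for it.

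**Lemma 8.** The Gauss curvature $\mathsf K$ of $\mathsf g$ satisfies $-\mathsf K\asymp r^2$.

*Proof.* All derivatives here refer to $\mathsf g_0$. Let $\lambda_i=\log r_i^{-2}$ and $c_i=r_i^{-2}/\sum_jr_j^{-2}$. In polar coordinates about $\mathbf e_i$ one finds $\Delta\lambda_i=2$. Hence
$$\mathsf K=\frac{1-\frac12\Delta\log U}{2U}=-\frac1{4U}\sum_{i<j}c_ic_j|\nabla\lambda_i-\nabla\lambda_j|^2.$$
Since $\sum r_i^2=2$, we have $\sum r_i^2\nabla\lambda_i=0$. If the three gradients were equal, they would all vanish. This would force all three coordinates to vanish, which is impossible. So the sum is positive on $\mathbb S$.

Near $\pm\mathbf e_3$ we have $c_3\asymp1$, $c_1,c_2\asymp r_3^2$ and $|\nabla\lambda_3|\asymp r_3^{-1}$, while $\nabla\lambda_1$ and $\nabla\lambda_2$ are bounded. Thus the sum is comparable to $1$ there. The same holds near the other punctures. ∎

On a geodesic with arclength $\sigma$, define *Newtonian time* by $d\theta=d\sigma/(2U)$. By Maupertuis' principle and the homogeneity of $U$, the geodesic $\mathbf n(\theta)$ satisfies $|\mathbf n'|^2=2U$ and $\mathbf n''=\nabla U(\mathbf n)$ in $\mathbb R^3$. In coordinates,
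$$n_i''=-\Big(\frac M2\sum_{j\ne i}r_j^{-4}\Big)n_i.\tag{7.1}$$
The coefficient in parentheses lies between $M$ and $Mn_i^{-4}$. By Sturm comparison, an interval on which $n_i\ne0$ has length at most $\tau:=\pi/\sqrt M$.

**Lemma 9.** Let $f:[0,\infty)\to(0,\infty)$ be nonincreasing. There is a geodesic ray in $\mathbb S$, defined for all Newtonian times $\theta\ge0$, along which:

1. $r$ is Lipschitz in $\theta$, with a constant independent of $f$;
2. $r\ge1$ at arbitrarily large times;
3. $\min_{[0,\theta]}r\le f(\theta)$ for all $\theta\ge2\tau$.

*Proof.* Call the six disjoint regions $\{\pm n_i>\sqrt3/2\}$ *cusps*. Their complement is the compact set $\{r\ge1\}$.

*The itinerary.* The coordinate reflections are isometries. Their fixed arcs are complete geodesics, which cut $\mathbb S$ into eight ideal triangles. By Lemma 8, the universal cover is a complete, simply connected surface of negative curvature. It is tiled by the lifted triangles. Each side separates it, so the dual graph is a trivalent tree. A geodesic starting inside a triangle crosses each side at most once.

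Choose integers $a_j\to\infty$. Let $\Delta_0,\Delta_1,\dots$ be a path in the tree that, after leaving $\Delta_0$, turns left $a_1$ times, right $a_2$ times, left $a_3$ times, and so on. In the $j$th block of triangles, the path winds about one ideal vertex. This vertex changes between blocks.

Fix a point $o$ inside $\Delta_0$ with $r(o)>1$. A geodesic segment from $o$ to the interior of $\Delta_n$ follows the chosen path. At each change of block it meets the lift of $\{r\ge1\}$ within the two adjacent triangles. Otherwise it would remain in one cusp, and the vertex would not change.

These subsets of pairs of triangles are compact. Let $n\to\infty$ and take a limit of the initial directions. The limiting ray meets each of these compact sets, so it follows the whole path. In particular, each of its visits to a cusp ends.

*The Lipschitz bound.* During a visit to the cusp at $\pm\mathbf e_i$, the function $|n_i|$ has an interior maximum, at $\theta_0$ say. By (7.1), it is concave with bounded second derivative. Thus
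$$|n_i'|^2\lesssim|n_i(\theta_0)|-|n_i|\le1-|n_i|\le r_i^2.$$
It follows that $|r_i'|\le|n_i'|/r_i\lesssim1$. Outside the cusps, $|\mathbf n'|\lesssim1$. This proves (1).

*The depths.* Suppose the vertex of the $j$th block lies over $\pm\mathbf e_i$. Then $n_i\ne0$ throughout the block, so the block takes time at most $\tau$. The same bound holds for $\Delta_0$. During the block, the longitude about $\mathbf e_i$ changes by $a_j\pi/2$, at speed at most $|\mathbf n'|/r_i\lesssim r^{-2}$. Hence $r\le Ca_j^{-1/2}$ at some time $\theta\le(j+1)\tau$.

So $r$ oscillates infinitely often between values at least $1$ and values below $1/2$. By (1), the total Newtonian time is infinite, and (2) holds. Choosing $a_j$ with $Ca_j^{-1/2}\le f((j+2)\tau)$ gives (3). ∎

## 8. Proof of Theorem 1

Fix a ray as in Lemma 9. Implicit constants in this section do not depend on $f$.

Lift the ray to the universal cover and extend it to a complete geodesic. Let $(\sigma,h)$ be the global Fermi coordinates about it, so that the ray is $\{h=0,\ \sigma\ge0\}$. Then
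$$\mathsf g=J^2d\sigma^2+dh^2,\qquad J_{hh}=-\mathsf KJ,\qquad J(\sigma,0)=1,\quad J_h(\sigma,0)=0.$$
Let $\bar r(\sigma)$ and $\theta(\sigma)$ be the values of $r$ and of Newtonian time along the ray. By Lemma 8 and the Lipschitz bound on $\log r$,
$$r\asymp\bar r,\qquad J\asymp1,\qquad\frac{J_h}{hJ}\asymp\bar r^2\qquad(0<|h|\le1).\tag{8.1}$$

We will choose a small $h_*>0$, and then a small $\delta$. Fix $\sigma_*>0$ with $\bar r(\sigma_*)\ge1$. For $|h_0|\le h_*$ and $\ell_0+\ell_0^3\le\delta$, take the admissible data with $z_0$ the projection of $(\sigma_*,h_0)$ and $v_0$ in the direction $-\partial_\sigma$.

Let $(\sigma(t),h(t))$ be the lift of $\mathbf n=q/|q|$. By Proposition 5, the values of $r$ at $z$, $q$ and $\mathbf n$ are comparable. Let $T$ be the first time at which
$$\sigma=0,\qquad\text{or}\qquad|h|=h_*,\qquad\text{or}\qquad\ell+p=\delta.\tag{8.2}$$
In Steps 1 and 2 we work up to $T$, as long as $Z\le1$. Step 2 removes this last restriction.

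**Step 1: the centres nearly follow a geodesic.** By (5.7), $\frac d{dt}|q|=O(b)$ and
$$|q|^4|\dot{\mathbf n}|^2=2U(\mathbf n)\big(1+O((p^2+Z^2)r^2)\big).$$
The relative error is small, since $Z^2r^2=\eta^6$. Let $\nu$ be a Euclidean unit vector orthogonal to $\mathbf n$ and $\dot{\mathbf n}$. Again by (5.7),
$$|q|^4\,\ddot{\mathbf n}\cdot\nu=\partial_\nu U(\mathbf n)+O(Z^2/r).$$
The geodesic curvature of $\mathbf n$ for $\mathsf g$ is therefore
$$\frac1{\sqrt{2U}}\Big(\frac{\ddot{\mathbf n}\cdot\nu}{|\dot{\mathbf n}|^2}-\frac{\partial_\nu U}{2U}\Big)=O\big((p^2+Z^2)r^2\big).$$
With primes now denoting derivatives in $\mathsf g$-arclength, this gives
$$h''=(1-h'^2)\frac{J_h}J+O\big((p^2+Z^2)\bar r^2\big).\tag{8.3}$$

In particular $|h''|\lesssim1$. Initially $h'=0$. Integrating $h'h''$ from the last zero of $h'$ gives $h'^2\lesssim h_*$. Fix $h_*$ so small that $|h'|\le1/2$. Then $-\dot\sigma\asymp\bar r^{-2}$, and hence
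$$-\frac d{dt}\theta(\sigma(t))\asymp1,\qquad\Big|\frac d{dt}\bar r(\sigma(t))\Big|\lesssim1\quad\text{a.e.}\tag{8.4}$$
The second estimate uses Lemma 9(1).

**Step 2: the solitons remain well separated.** Put $\bar Z=\ell^3/\bar r^4\asymp Z$. We claim that, for a large constant $A$,
$$\bar Z\le Ap+\ell^{1/3}.\tag{8.5}$$
This holds at $t=0$. Wherever it fails, $p\le\bar Z$ and $\ell/\bar r=(\ell\bar Z)^{1/4}\le\bar Z$. At almost every such time, (5.6) and (8.4) give
$$\frac d{dt}\big(\bar Z-Ap-\ell^{1/3}\big)\le C\frac{\bar Z}\ell\Big(p+\frac\ell{\bar r}\Big)-cA\frac{\bar Z^2}\ell\le(2C-cA)\frac{\bar Z^2}\ell<0.$$
This proves (8.5).

Thus $Z\lesssim\delta^{1/3}$. For small $\delta$, Proposition 5 therefore applies up to and slightly beyond $T$. By (8.4), $T\lesssim\theta(\sigma_*)$ is finite.

**Step 3: shooting.** Decrease $\delta$ so that (8.1), (8.3) and (8.5) give $hh''>0$ whenever $|h|=h_*$. Then $|h|$ exceeds $h_*$ immediately after first reaching it. Also, $\sigma$ strictly decreases and $\ell+p$ strictly increases. Every exit in (8.2) is thus strict. It follows that $T$ and the state at time $T$ depend continuously on $(\ell_0,h_0)$.

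Define $\ell_+$ by $\ell_++\ell_+^3=\delta$. For fixed $\sigma_*$, the times $T$ are bounded above and $r$ is bounded below. Hence (5.6) gives $(\ell+p)(T)\le C_*\ell_0$, where $C_*$ depends on the ray and on $\sigma_*$. Choose $0<\ell_-<\ell_+$ with $C_*\ell_-<\delta$.

On $[\ell_-,\ell_+]\times[-h_*,h_*]$, consider the continuous functions
$$\Xi_1=\min\{\sigma(T),\,h_*-|h(T)|\}-\big(\delta-(\ell+p)(T)\big),\qquad\Xi_2=h(T).$$
Their boundary values are as follows.

* If $h_0=\pm h_*$, then $T=0$ and $\Xi_2=\pm h_*$.
* If $\ell_0=\ell_+$, then $T=0$ and $\Xi_1\ge0$.
* If $\ell_0=\ell_-$, then $(\ell+p)(T)<\delta$. So the minimum vanishes, and $\Xi_1<0$.

By the Poincaré–Miranda theorem, $\Xi_1$ and $\Xi_2$ have a common zero. There $h(T)=0$ and
$$\min\{\sigma(T),h_*\}=\delta-(\ell+p)(T).$$
By (8.2), one of the two sides vanishes, so both do. We have found a solution with
$$\sigma(T)=0,\qquad(\ell+p)(T)=\delta.$$

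**Step 4: conclusion.** By Lemma 9(2), we can let $\sigma_*\to\infty$ along a sequence. By (8.4), the corresponding times $T_n$ tend to infinity, and
$$\theta(\sigma(T_n-t))\asymp t.$$
Consequently $r(z_n(t))$ is bounded below on bounded intervals, uniformly in $n$. Lemma 7 produces a Schwartz solution $u$ with mass $4M$, zero energy and constant $\|xu\|$.

The function $\ell_n$ decreases, and $\ell_n\le r(z_n)$. Thus Lemma 9(3) gives
$$\ell_n(t)\le\min_{0\le t'\le t}r(z_n(t'))\lesssim\min_{0\le\theta(\sigma)\le ct}\bar r(\sigma)\le f(ct),\qquad t_0:=2\tau/c\le t\le T_n.$$
By (6.1), $\|\nabla u(t)\|\ge c'/f(ct)$ for $t\ge t_0$. The constants $c,c'>0$ do not depend on $f$.

Choose $f(\theta)=c'/F(\theta/c)$. Then $u(\cdot+t_0)$ satisfies part (1) of Theorem 1. By (6.3), its transform (1.1) satisfies part (2). ∎
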